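\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\bc}{\mathsf{bc}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\DS}{H_{\mathrm{DS}}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\VV}{\mathbb V}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sch}{sch}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}

\title{Mirror Symmetry for Chiralized Quiver Varieties}
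\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A 3D $\mathcal N=4$ gauge theory has two boundary vertex superalgebras. The A-twisted one is a BRST reduction of free fields. The B-twisted one should extend a current algebra by boundary monopole operators. Costello and Gaiotto conjectured that mirror symmetry exchanges the two. We construct the B-twisted algebra with principal Nahm pole, monopoles included, for any product of general linear groups with cotangent matter. We then prove the conjecture, up to an explicit number of free fermions, for linear and cyclic quivers with arbitrary gauge dimensions and framing above an explicit bound. This covers the ADHM quivers of all ranks, their cyclic generalizations, and $U(k)$ with $n\ge 2k$ flavors. We also identify the B-twisted algebras of star-shaped quivers with the genus zero chiral algebras of class $\mathcal S$ in type A.
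\end{abstract}

\tableofcontents

\section{Introduction}

Costello and Gaiotto \cite{CG} attached two vertex superalgebras to a three-dimensional $\mathcal N=4$ gauge theory, one for each topological twist. The A-twisted (or H-twisted) algebra $\cV^A$ is a BRST reduction of $\beta\gamma$- and $\bc$-systems. For a quiver theory it is a chiral analogue of the Nakajima quiver variety. It has been studied from this viewpoint for Hilbert schemes \cite{AKM}, for hypertoric varieties \cite{AFM}, and for general quivers by Coman, Shim, Yamazaki and Zhou \cite{CSYZ1,CSYZ2}.

The B-twisted (or C-twisted) algebra $\cV^B$ is the corresponding object for the Coulomb branch. Its perturbative part is known, but it must also contain boundary monopole operators. The mirror symmetry conjecture of \cite{CG} states that $\cV^A$ of a theory is $\cV^B$ of its mirror.

For abelian theories this was proved by Ballin, Creutzig, Dimofte and Niu \cite{BCDN}. There the monopoles are simple currents. For non-abelian groups they are not, and one imposes a Nahm pole at the boundary; see Okazaki \cite{O} for the physics of these boundary conditions. Yoshida \cite{Y} recently determined the state space of $\cV^B$. It is a sum of twisted Drinfeld--Sokolov cohomologies $\cH_m$, one for each dominant magnetic charge $m$. He poses the construction of a simple vertex superalgebra on this space as an open problem. He solves it for $SU(2)$ with $N_f\ge3$ flavors, and obtains mirror symmetry up to free fermions for $N_f=4$. We know of no other non-abelian case in the literature.

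\subsection{Core mathematical results}

The first result supplies the B-side. The precise statements are Proposition \ref{prop:K} and Theorem \ref{thm:magnetic}.

\begin{thm}\label{thm:A}
Let $G$ be a product of general linear groups and $N$ a finite-dimensional representation. There is a simple vertex superalgebra $\cV^B(G,N)$ which contains $\cH_0$ and decomposes as $\bigoplus_m\cH_m$ over it, with the parities prescribed in \cite{Y}.
\end{thm}

Now consider the cyclic quiver with nodes $i\in\mathbb Z/\ell$, gauge dimensions $\mathbf v$ and framing dimensions $\mathbf w\neq0$. A linear quiver is a cyclic one with an extra node at which $v_i=w_i=0$. As in \cite{CSYZ2}, let $\mathsf C$ be the Cartan matrix and put $\mathbf u=\mathbf w-\mathsf C\mathbf v$. Write $a_+=\max(a,0)$. The main result, Theorem \ref{thm:mirror}, is the following.

\begin{thm}\label{thm:B}
Suppose that
\begin{equation}\label{eq:cond}
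w_i\ \ge\ (v_i-v_{i-1})_++(v_i-v_{i+1})_+\qquad\text{for all } i,
\end{equation}
and let $(G^!,N^!)$ be the mirror quiver gauge theory. Then
\[
\cV^B(G^!,N^!)\ \cong\ \cV^A(\mathbf v,\mathbf w)\otimes\bc^{r},\qquad r=\dim N^!-\ell-\mathbf u\cdot\mathbf v ,
\]
where $\bc^r$ denotes $r$ pairs of free fermions.
\end{thm}

Condition \eqref{eq:cond} allows every $\mathbf v$. It agrees with the balance condition $u_i\ge0$ of \cite{CSYZ2}, except at nodes where $v_{i-1},v_i,v_{i+1}$ is strictly monotone. The same method treats a mirror pair whose other member is in general non-Lagrangian; see Theorem \ref{thm:star}.

\begin{thm}\label{thm:C}
The B-twisted algebra of the star-shaped quiver with central node $\GL_n$ and $b$ full legs is, up to free fermions, the genus zero chiral algebra of class $\mathcal S$ for $\GL_n$ with $b$ punctures.
\end{thm}

This is a chiral form of the duality of \cite{BTX}, whose counterpart for Coulomb branches is proved in \cite{BFN}.

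The link between the two sides is the Feigin--Frenkel center. It acts on integrable modules through opers without monodromy \cite{FG}. We use the flat sections of these opers to couple symplectic fermions to Arakawa's chiral universal centralizer \cite{A}, and this defines $\cV^B$. The coupling commutes with BRST reduction, so the mirror quiver can be cut into single flavors and single arrows. Each piece is then recognized from its character and its simplicity.

Several ideas are borrowed. The cutting follows the brane picture of \cite{HW} and the bow varieties of \cite{NT}. Coupling a vertex algebra to a regular connection appears in \cite{FL}. Elliptic determinants were applied to Schur indices in \cite{BDF}, and the splitting of fields of weight $1/2$ is from \cite{GS}.

Two things are not proved here. Theorem \ref{thm:B} does not cover balanced quivers violating \eqref{eq:cond}, such as $T[U(n)]$ for $n\ge3$. We also do not show that the simple algebra structure on $\bigoplus_m\cH_m$ is unique.

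\subsection{Structure of the paper}

Section \ref{sec:opers} collects facts about the critical level and introduces flat frames. Section \ref{sec:B} constructs $\cV^B$ and computes its magnetic sectors. Section \ref{sec:blocks} identifies the elementary pieces, and Section \ref{sec:mirror} glues them. The existence of flat frames is proved in Appendix \ref{app}.

\section{Opers at the Critical Level}\label{sec:opers}

We work over $\C$, and ``vertex algebra'' includes the super case. Translation is denoted by $T$ and the grading operator by $\Delta$. The algebra $\bc(N)$ is generated by odd fields $c\in N$ and $b\in N^*$. A vertex algebra containing $\bc(N)$ is the tensor product of $\bc(N)$ and its commutant. We write $H$ for relative BRST cohomology, and set
\[
(q)=\prod_{k\ge1}(1-q^k),\qquad \theta(u)=\prod_{k\ge0}(1-uq^k)(1-u^{-1}q^{k+1}).
\]

\subsection{Oper algebras}

For a dominant weight $m$ of $\GL_n$, put $e_i=m_i+n-i$ and $|m|=\sum_i m_i$. The critical level is $\kappa_c(x,y)=-n\tr xy+\tr x\tr y$. The center $Z$ of $V^{\kappa_c}(\mathfrak{gl}_n)$ is the differential polynomial ring on the coefficients of an oper
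\[
L=\partial^n+S_1\partial^{n-1}+\dots+S_n .
\]
We normalize $L$ to have exponents $e_1,\dots,e_n$ on the Weyl module $\VV_m$. Let $\cA$ be the companion matrix, so that Wronskian matrices of solutions of $Lf=0$ are killed by $\nabla=\partial+\cA$. For $G=\prod_a\GL_{n_a}$ we take one oper for each factor. Let $\cR$ be the polynomial ring on the modes of the $S_i$.

\begin{defn}
An \emph{oper algebra} for $G$ is a graded vertex algebra $A$ with a graded homomorphism $Z\to A$ having two properties.
\begin{enumerate}
\item $A=\bigoplus_mA_m$, where the \emph{sector} $A_m$ is the generalized eigenspace of the weight zero modes of $Z$ with exponents $e(m)$. In each sector the weights are bounded below and the weight spaces are finite-dimensional.
\item Let $R$ be the quotient of $\cR$ by the annihilator of finitely many homogeneous vectors of one sector. Then $\nabla$ is trivial over $R((z))$, locally on $\operatorname{Spec}R$.
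\end{enumerate}
\end{defn}

Such a ring $R$ has a unique maximal homogeneous ideal. Modulo this ideal, $L$ is the Euler operator with solutions $z^{e_i}$. Consider the map which sends a solution over $R$ to its coefficients at $z^{e_1},\dots,z^{e_n}$. The ideal generated by its determinant is homogeneous and is not contained in the maximal one, so the map is bijective. Hence there is a unique basis of solutions
\begin{equation}\label{eq:frame}
f_i(z)=z^{e_i}+\sum_{k\notin\{e_1,\dots,e_n\}}f_{i,k}z^k .
\end{equation}
By uniqueness, the $f_{i,k}$ are commuting operators on $A_m$ of weight $k-e_i$. On any finite set of vectors they act as elements of $\cR$. Let $\Phi(z)$ be the Wronskian matrix of \eqref{eq:frame}. Both $\Phi$ and $\Phi^{-1}$ are matrices of fields, but in general they are not vertex operators. The next proposition repairs this by adjoining a choice of basis $x\in G$.

\begin{prop}\label{prop:frame}
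The space $A^{\fr}=A\otimes\cO(G)$ has a graded vertex algebra structure extending that of $A$. It is generated by $A$ and the entries of the commuting fields $g(z)=\Phi(z)x$ and $g(z)^{-1}$. Right translations act by automorphisms, and $(A^\fr)^G=A$. If $A$ is simple, then $A^\fr$ has no proper nonzero $G$-stable ideal.
\end{prop}

\subsection{Chiral differential operators and their reductions}

Let $D_n$ be the algebra of chiral differential operators on $\GL_n$ at the critical level. It is generated by its left currents and $\cO(\GL_n)$, and it also contains commuting right currents. Let $W^L_n$ and $W^R_n$ be its principal Drinfeld--Sokolov reductions which retain the left, respectively right, currents. Reducing on both sides gives the chiral universal centralizer $I_n$. Put
\begin{gather*}
\ch\VV_m(x)=\frac{\det(x_a^{e_i})}{\delta(x)},\qquad \delta(x)=(q)^n\prod_{a<b}x_a\theta(x_b/x_a),\\
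\zeta_m=\frac{q^{-\langle\rho,m\rangle}}{(q)^n}\prod_{i<j}(1-q^{e_i-e_j}).
\end{gather*}
We use the following results of \cite{AG,FG,FG2,A}. They are stated there for semisimple groups, and pass to $\GL_n$ on adjoining the center of the group.

\begin{enumerate}
\item[(C1)] On every $\GL_n[[z]]$-integrable module at the critical level, $Z$ acts through opers which are trivial as connections. The functor $\DS$ is concentrated in degree zero on such modules, and $\ch\DS(\VV_m)=\zeta_m$.
\item[(C2)] The left and right copies of $Z$ in $D_n$ agree up to the Chevalley involution; we use the left oper. The algebras $D_n$, $W_n^L$, $W_n^R$, $I_n$ are simple and conformal. They are oper algebras, and their sectors have the respective characters
\[
\ch\VV_m(x)\ch\VV_m(y^{-1}),\qquad \ch\VV_m(x)\,\zeta_m,\qquad \zeta_m\ch\VV_m(y^{-1}),\qquad \zeta_m^2 .
\]
The extreme matrix coefficient of weight $m$ has a nonzero class in $I_{n,m}$.
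\item[(C3)] For integrable $M$ there are natural isomorphisms $H(D_n\otimes M)\cong M$ and $H(W^R_n\otimes M)\cong\DS(M)$, both concentrated in degree zero. They are multiplicative when $M$ is a vertex algebra. The first sends the left currents of $D_n$ to the currents of $M$, and both identify the two opers. The same holds with left and right exchanged.
\end{enumerate}

The four algebras in (C2) also contain the current $h=\partial\log\det$. It satisfies $h_{(0)}=0$, and $h_{(1)}S_1$ is a nonzero scalar. The non-negative modes of $h$ and of the conformal vector preserve $Z$, since they act on currents by infinitesimal spectral flows and coordinate changes.

\section{The B-Twisted Vertex Superalgebra}\label{sec:B}

\subsection{Coupling to matter}

Let $A$ be an oper algebra and $N$ a representation of $G$. In $A^\fr\otimes\bc(N)$ the fields
\[
\tilde b=bg,\qquad \tilde c=g^{-1}c
\]
form another $\bc$-system. We grade $\bc(N)$ so that $\tilde c$ has weight $0$ and $\tilde b$ has weight $1$. Let $C$ be the commutant of $\tilde b$ and $\tilde c$. The fields $\tilde b$ and $\partial\tilde c$ generate the simple symplectic fermion algebra $SF$ of $N\oplus N^*$. It is the kernel of $\tilde b_{(0)}$ in the $\bc$-system.

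\begin{defn}
With $s=\Res_z b(z)\Phi(z)$, set
\begin{equation}\label{eq:K}
K(A,N)=(C\otimes SF)^G=\{v\in A\otimes\bc(N)\ :\ s\,v=0\}.
\end{equation}
The \emph{B-twisted algebra} is $\cV^B(G,N)=K(I_G,N)$, where $I_G=\bigotimes_aI_{n_a}$.
\end{defn}

The two descriptions in \eqref{eq:K} agree because $\tilde b_{(0)}=sx$. The first shows that $K(A,N)$ is a vertex subalgebra which depends, up to isomorphism, only on $N\oplus N^*$. It contains $Z$, $b$ and $\nabla c=g\,\partial\tilde c$.

The fermion number $F$ gives $c$ charge $1$ and $b$ charge $-1$, and we record it by $t^F$. In our examples parity equals $F$ modulo $2$, so supercharacters determine graded dimensions. By the \emph{spins} of $N$ we mean those of the principal $\mathfrak{sl}_2$, with multiplicity.

\begin{prop}\label{prop:K}\leavevmode
\begin{enumerate}
\item If $A$ is simple, so is $K(A,N)$.
\item Suppose $A$ contains currents at the level required for BRST reduction, and that they commute with $Z$. Then $H(K(A,N))$ is the kernel of $s$ in $H(A)\otimes\bc(N)$.
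\item $K(A,N)=K^\red(A,N)\otimes\bc^{d}$, where $d$ is $\dim N$ minus the number of spins. The factor $K^\red$ contains the commutant of $Z$ in $A$, and
\begin{equation}\label{eq:char}
\sch K^\red(A,N)_m=\sch A_m\cdot\frac{\prod_{\text{spins }j}\theta(tq^{-j})}{\prod_{\text{weights }\nu}\bigl(1-tq^{\langle\nu,m+\rho\rangle}\bigr)} .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
(1) By Proposition \ref{prop:frame}, neither $C$ nor $C\otimes SF$ has a proper nonzero $G$-stable ideal. Let $\mathcal J\ne0$ be an ideal of $K(A,N)$. The vectors $v_{(k)}j$ with $v\in C\otimes SF$ and $j\in\mathcal J$ span a $G$-stable ideal, so they span everything. Projecting to invariants gives $\mathcal J=K(A,N)$.

(2) Put $s'=\Res_z z^{-1}\Phi(z)^{-1}c(z)$. The components of $s$ and $s'$ satisfy the Clifford relations, so
\begin{equation}\label{eq:cliff}
A\otimes\bc(N)=K(A,N)\otimes\Lambda(s').
\end{equation}
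Both operators anticommute with the BRST differential. Hence \eqref{eq:cliff} induces a decomposition of complexes.

(3) The constant part $f$ of $\cA$ is a principal nilpotent. Choose a graded decomposition $N=N'\oplus\ker f$, and split $c=c'+c''$ accordingly. Projected to $fN$, the operator $\nabla|_{N'}$ is $f$ plus strictly triangular terms. It is therefore invertible as a differential operator over $Z$. So $K(A,N)$ contains fields of the form $c'+(\text{terms linear in }c'')$. Together with $b|_{N'}$ they generate a copy of $\bc(N')$, and we let $K^\red$ be its commutant. The components of $c''$ have weights $-j$, and those of $s'$ have weights $\langle\nu,m+\rho\rangle$. Now \eqref{eq:char} follows from \eqref{eq:cliff}.
\end{proof}

\subsection{Magnetic sectors}

We recall the state space of \cite{Y}. Let $V(\mathfrak s)$ be the affine algebra of $\mathfrak s=\mathfrak g\oplus\mathfrak g^*\oplus\Pi(N\oplus N^*)$ introduced in \cite{CG}. It is generated by $\mathfrak g$-currents $J$ of level $k=\tr_N-\kappa_{\mathfrak g}$, a commutative connection $\phi$, and odd currents. Here $\kappa_{\mathfrak g}$ is the Killing form. Let $\cH_m(N)$ be the BRST cohomology of the spectral flow of $V(\mathfrak s)$ by $m$, for the constraints $J|_{\mathfrak n}=0$ and $\phi\in f+\mathfrak b$. Its parity is shifted by $k(m,m)$. We label the sectors so that the oper of $\phi$ has exponents $e(m)$.

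We need \cite[Theorem 3.15, Corollary 3.16]{Y} only for $N=0$. It says that $\cH_m(0)$ is concentrated in one degree and that the shifted vacuum has a nonzero class. Measured from the weight of this class, the character is $q^{2\langle\rho,m\rangle}\zeta_m^2$.

\begin{thm}\label{thm:magnetic}
There is an isomorphism of vertex algebras $\cV^B(G,N)_0\cong\cH_0(N)$, under which $\cV^B(G,N)_m\cong\cH_m(N)$ as modules.
\end{thm}

\begin{proof}
Steps 1 and 2 treat $N=0$, where we may assume $G=\GL_n$.

\emph{Step 1: a common deformation.} Work over $\C[\epsilon]$ localized at $(\epsilon)$. Let $\mathcal W^\pm$ be the principal W-algebra at level $\kappa_c\pm\epsilon\tr$, with generators $P_i^\pm$ lifting $S_i$. Let $\mathcal T\subset(\mathcal W^+\otimes\mathcal W^-)[\epsilon^{-1}]$ be generated by the $P_i^+$ and the elements $P_i'=(P_i^+-P_i^-)/\epsilon$.

We deform $I_n$ by using differential operators at the levels $\kappa_c\pm\epsilon\tr$. Its cohomology receives $\mathcal W^+\otimes\mathcal W^-$, where we twist the right action by the Chevalley involution.

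To deform $\cH_m(0)$, take commuting currents $J_1,J_2$ of levels $\kappa_c\pm\epsilon^{-1}\tr$. Use the integral form generated by $J=J_1+J_2$ and $\phi=\epsilon J_1$. For $\epsilon\ne0$ the complex is a tensor product of two twisted Drinfeld--Sokolov complexes. For $m=0$ it contains the rescaled Drinfeld--Sokolov complexes built on $\phi$ and on $\phi-\epsilon J$, and these coincide modulo $\epsilon$. Feigin--Frenkel duality \cite{FBZ} identifies their cohomologies with $\mathcal W^\pm$. This holds integrally, because the Miura maps embed both sides as saturated submodules of the same Heisenberg algebra.

In both families $P_i^+\equiv P_i^-$ modulo $\epsilon$. Each special fiber has cohomology in a single degree, so in that degree the family has no $\epsilon$-torsion. Therefore $\mathcal T$ acts on $I_{n,m}$ and on $\cH_m(0)$.

The extreme matrix coefficient and the shifted vacuum are cocycles for all $\epsilon$. For irrational $\epsilon$ they have the highest weights of $\DS(\VV_m)\otimes\DS(\VV_m)$ and of the product of two $m$-twisted reductions of vacuum modules, respectively. By the duality theorem of \cite{AF}, the reduction of $\VV_m$ at an irrational level is isomorphic to the $m$-twisted reduction of the vacuum module at the dual level. So at $\epsilon=0$ the two classes are nonzero highest weight vectors for $\mathcal T$ with the same eigenvalues.

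\emph{Step 2: $I_{n,m}$ is a simple graded $\mathcal T$-module.} This is a form of the Kashiwara lemma of \cite{FG}. Commutators of $P_i'$ with $Z$ give the second Gelfand--Dickey bracket. The Hamiltonian vector field of a pseudodifferential operator $X$ is
\[
L\mapsto(LX)_+L-L(XL)_+ ,
\]
and it moves solutions by $f\mapsto(XL)_+f$. Every differential operator of order less than $n$ has the form $(XL)_+$. Since $\Phi$ is invertible, such an operator can take arbitrary values on $f_1,\dots,f_n$. Hence there are normally ordered sums $D_{i,k}$ of modes of the $P'_j$, with coefficients acting through $\cR$, such that
\[
[D_{i,k},f_{j,l}]=\delta_{ij}\delta_{kl}.
\]
The operator $D_{i,k}$ has weight $e_i-k$.

Let $v$ be a vector of lowest weight $a$ in a nonzero graded subquotient. It is killed by $f_{i,k}$ for $k<e_i$ and by $D_{i,k}$ for $k>e_i$. Apply to $v$ the ordered monomials in the remaining operators, with the $f$'s on the left. The resulting vectors are linearly independent, as one sees by applying first the lowering $f$'s and then the lowering $D$'s. So the subquotient has character at least
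\[
q^a\prod_i\prod_{k\notin\{e_j\}}(1-q^{|k-e_i|})^{-1}=q^{a+2\langle\rho,m\rangle}\zeta_m^2 .
\]
A proper nonzero submodule and its quotient would then exceed $\ch I_{n,m}=\zeta_m^2$.

By Step 1, $I_{n,m}$ is thus a subquotient of $\cH_m(0)$. The characters agree, so the two modules are isomorphic. For $m=0$ both are generated by the vacuum, so they are the same quotient algebra of $\mathcal T$.

\emph{Step 3: matter.} Let $\mathcal D$ be the algebra of chiral differential operators on $G$ with left level $-\kappa_{\mathfrak g}$, and let $g$ be its tautological matrix. Its invariants under right translations are generated by the left currents $J$ and by $\phi=-\partial g\,g^{-1}$. They form $V(\mathfrak s)$ for $N=0$. Let $j$ denote the currents of $\bc(N)$. The fields $J+j$, $\phi$, $b$ and $(\partial+\phi)c$ freely generate $V(\mathfrak s)$ inside $\mathcal D^G\otimes\bc(N)$. Comparing characters shows that this subalgebra is the kernel of $\tilde b_{(0)}$, where $\tilde b=bg$ and $\tilde c=g^{-1}c$.

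Spectral flow fixes $\tilde b$ and $\tilde c$. It sends $\bc(N)$ to itself with parity shifted by $\tr_N(m^2)\equiv k(m,m)$. Let $(\mathcal C_m,Q)$ be the flowed BRST complex of $\mathcal D$, and let $\gamma$ be the ghost of the constraint on $J$. The differential on $\mathcal C_m\otimes\bc(N)$ is $Q+\langle\gamma,j\rangle_{(0)}$. The fields $\tilde b$ and $\tilde c$ are closed. As in \eqref{eq:cliff}, $\cH_m(N)$ is therefore the $G$-invariant kernel of $\tilde b_{(0)}$ on the cohomology.

We remove the second term of the differential, following \cite{ACF}. The fields $\phi$, $\gamma$ and the antighosts of the constraint on $\phi$ generate a commutative dg algebra $E$. It is the classical Drinfeld--Sokolov complex, with cohomology $Z$ in degree zero. Since $H^1(E)=0$ and $\mathfrak n$ is nilpotent, the Maurer--Cartan element $\gamma$ is trivialized by some $u\in\exp(\mathfrak n\otimes E^0)$. After multiplying $u$ by a closed element, we may assume that it takes $\phi$ to companion form in cohomology.

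The operator $\langle\log u,j\rangle_{(0)}$ is locally nilpotent. Indeed, on a given vector its $p$-th power raises the $\rho$-charge of the fermions by at least $p$, and their energy by at most a constant times $p$. The minimal energy grows quadratically with the charge. The exponential of this operator conjugates the differential to $Q$, because the level of $j$ vanishes on $\mathfrak n$.

The $G$-invariant cohomology is now $\cH_m(0)\otimes\bc(N)=I_{G,m}\otimes\bc(N)$, and $\tilde b$ has become $b\,ug$. The class of $ug$ is a fundamental matrix of $\nabla$, so it differs from $\Phi$ by an invertible matrix independent of $z$. Hence the kernel of $\tilde b_{(0)}$ is the kernel of $s$.
\end{proof}

Theorem \ref{thm:A} follows from Theorem \ref{thm:magnetic}, Proposition \ref{prop:K}(1) and (C2).

\section{Elementary Blocks}\label{sec:blocks}

We attach a vertex algebra to a single flavor and to a single arrow:
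\[
\mathsf F_n=K^\red(D_n,\C^n),\qquad
\mathsf B_{n,n'}=K^\red\bigl(W^L_n\otimes W^R_{n'},\Hom(\C^{n'},\C^n)\bigr).
\]
Here $n'\in\{n,n-1\}$, and $n'=n$ for $\mathsf F_n$. The block $\mathsf B_{1,0}$ is just $D_1$, so we assume $n'\geq1$.

Each block is simple and contains critical currents for $\GL_n$ and $\GL_{n'}$. The group $\Gamma=\GL_n\times\GL_{n'}\times\C^\times$ acts on it, the last factor through $F$. We call the elements of the center of $\operatorname{Lie}\Gamma$ \emph{charges}. They are the linear combinations of $F$, $|m|$ and $|m'|$.

\subsection{Characters}

\begin{lem}\label{lem:char}
After a suitable charge is added to the grading,
\begin{gather*}
\sch\mathsf F_n=\frac{\theta(t\prod_a x_a/y_a)}{\prod_{a,b}\theta(x_a/y_b)},\qquad
\sch\mathsf B_{n,n}=\ch D_n(x,y)\prod_b\frac{\theta(ty_b)}{\theta(y_b)},\\
\sch\mathsf B_{n,n-1}=\ch D_n\bigl(x,(y,1)\bigr)\prod_b\theta(t^{-1}y_b^{-1}).
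\end{gather*}
\end{lem}

\begin{proof}
Adding a charge rescales $x$, $y$ and $t$ by powers of $q$, and we do so freely. We use Kronecker's sum and Frobenius' determinant:
\begin{gather*}
\psi(u):=\sum_{k\in\mathbb Z}\frac{u^k}{1-tq^k}=\frac{(q)^2\,\theta(tu)}{\theta(t)\theta(u)},\\
\det\psi(x_a/y_b)=\frac{\delta(x)\,\delta(y^{-1})\,\theta(t\prod_a x_a/y_a)}{\theta(t)\prod_{a,b}\theta(x_a/y_b)} .
\end{gather*}
After multiplication by $\theta(t)$, the $k$-th term of $\psi$ is a power series in $q$, divisible by $q^{-k}$ if $k<0$. So the sums below converge coefficientwise.

By \eqref{eq:char} and (C2),
\[
\sch\mathsf F_n=\frac{\theta(t)}{\delta(x)\delta(y^{-1})}\sum_{e_1>\dots>e_n}\frac{\det(x_a^{e_i})\det(y_b^{-e_i})}{\prod_i(1-tq^{e_i})}.
\]
By Cauchy--Binet the sum is $\det\psi(x_a/y_b)$. This gives the first formula.

For $\mathsf B_{n,n'}$, let $P$ be the determinant of the matrix with entries $(1-tq^{e_i-e'_j})^{-1}$. If $n'=n-1$ we complete the matrix by a column of ones. Cauchy's determinant and the identity $\theta(t/q)=-(t/q)\theta(t)$ give
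\[
\zeta_m\zeta_{m'}\frac{\prod_{j=0}^{n'-1}\theta(tq^{-j})}{\prod_{i,j}(1-tq^{e_i-e'_j})}
=\eta\; q^{\frac{(2n-n'-1)|m'|-(n-1)|m|}{2}}\;\frac{\theta(t)^{n'}P}{(q)^{n+n'}} .
\]
Here $\eta=1$ for $n'=n$, and $\eta=(-t)^{1-n}$ for $n'=n-1$. The left side, multiplied by $\ch\VV_m(x)\ch\VV_{m'}(y^{-1})$, is the supercharacter of the sector $(m,m')$. The power of $q$ on the right is removed by a charge. Cauchy--Binet gives
\[
\sum_{m'}\det(y_b^{-e'_j})\,P=\det(y_b^{-e_i})\prod_{b\le n'}\psi(y_b),
\]
where $y_n=1$ in the last determinant if $n'=n-1$. Summing over $m$ gives the second formula. The third follows in the same way, using $\delta(y^{-1},1)=\delta(y^{-1})\,(q)\prod_by_b^{-1}\theta(y_b)$ and $\theta(u^{-1})=-u^{-1}\theta(u)$.
\end{proof}

These are the characters of free fields, tensored with $D_n$ in the last two cases. We add a further charge so that all the free fields have weight $1/2$. Each block $B=\bigoplus_\Delta B^\Delta$ is then non-negatively graded, and its $\GL_n$-invariants of weight zero are the scalars. Let $\tau:B\to\C$ be the projection to the $\Gamma$-invariants of weight zero.

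\subsection{Nondegeneracy}

\begin{lem}\label{lem:omega}
Each block contains a $\Gamma$-invariant vector $\omega$ of weight two such that $\omega_{(0)}=T$, the operator $\omega_{(1)}-\Delta$ is a charge, and $\tau\circ\omega_{(2)}=0$.
\end{lem}

\begin{proof}
Write $B=K^\red(A,N)$. Let $a\in A$ be the conformal vector $\omega_A$ or one of the currents $h$. Let $Z^\fr\subset A^\fr$ be generated by $g^{\pm1}$. It is the differential polynomial ring on the solutions, with the Wronskians inverted, so its only constants are scalars.

Apply $a_{(k)}$ to $Tg=-\cA g$. Since $[a_{(k)},T]=ka_{(k-1)}$ and the non-negative modes of $a$ preserve $Z$, descending induction shows that $a_{(k)}g$ has entries in $Z^\fr$ for all $k\ge0$.

Suppose $\partial'$ is a $G$-equivariant derivation of $A^\fr$ which kills $A$ and preserves $Z^\fr$. Then $g^{-1}\partial' g$ is constant, so $\partial'$ is a central element of $\mathfrak g$. This applies to $\omega_{A,(0)}-T$, which therefore vanishes by weight. It then applies to $\omega_{A,(1)}-\Delta$ and to $h_{(0)}$.

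In a product $V'\otimes\bc(N)$, let $\pi$ take the coefficient of the fermionic vacuum. For $v\in V'$ we have $Y(\pi a,z)v=\pi\,Y(a,z)v$. So any mode of $a$ which preserves $V'$ acts on it as the same mode of $\pi a$.

Project $h$ and $\omega_A+\omega_{\bc}$ to $C$, add the conformal vector of $SF$ to the latter, and project both to $B$. On $G$-invariants, a central element of $\mathfrak g$ acting on $C$ is a multiple of the fermion number of $SF$. That number is a charge, because $\tilde b\tilde c-bc$ is a multiple of $\tr_N\cA$. We obtain $\omega$ with the first two properties, and currents $h'$ whose zero modes are charges. Their products with $Z$ are unchanged. In particular their modes preserve the sectors.

So $\tau\circ\omega_{(2)}$ can be nonzero only on the space $\mathfrak h$ of $\Gamma$-invariant vectors of weight one in the vacuum sector. By \eqref{eq:char}, $\dim\mathfrak h$ is twice the number of opers. The $S_1$'s are isotropic for the form $a_{(1)}a'$ and pair nondegenerately with the $h'$. Hence the $S_1$'s and the $h'$ form a basis of $\mathfrak h$, and the form is nondegenerate. Replacing $\omega$ by $\omega+Ta$ with $a\in\mathfrak h$ changes $\omega_{(1)}$ by the charge $-a_{(0)}$, and $\omega_{(2)}$ by $-2a_{(1)}$. A suitable $a$ gives the third property.
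\end{proof}

\begin{lem}\label{lem:pair}
Let $R$ be an irreducible representation of $\Gamma$, and suppose that $R$ and $R^*$ both first occur in $B$ in weight $\Delta$. Then $\tau(u_{(2\Delta-1)}v)$ is a nondegenerate pairing between their isotypic components in $B^\Delta$.
\end{lem}

\begin{proof}
Let the charge of Lemma \ref{lem:omega} act on $R$ by $\sigma$. Take $v\ne0$ of type $R$ and weight $\Delta$. By simplicity the vectors $u_{(k)}v$ span $B$. So there is $u$ of type $R^*$ with $\tau(Y(u,z)v)\ne0$. Choose $u$ of least weight $\Delta'\ge\Delta$; the function is then a multiple of $z^{-\Delta-\Delta'}$. Apply
\[
[\omega_{(2)},Y(u,z)]=z^2\partial_zY(u,z)+2z\,Y(\omega_{(1)}u,z)+Y(\omega_{(2)}u,z)
\]
to $v$, and then apply $\tau$. The left side vanishes, since $\omega_{(2)}v=0$ and $\tau\circ\omega_{(2)}=0$. The last term vanishes by minimality. What remains is $-(\Delta+\Delta')+2(\Delta'-\sigma)=0$. Thus $2\sigma=\Delta'-\Delta\ge0$. Exchanging $R$ and $R^*$ gives $\sigma\le0$, so $\Delta'=\Delta$.
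\end{proof}

\subsection{Identification of the blocks}

\begin{thm}\label{thm:blocks}
There are isomorphisms of vertex algebras, compatible with both current algebras,
\begin{align*}
\mathsf F_n&\cong\beta\gamma(\operatorname{Mat}_n)\otimes\bc(\det\boxtimes\det{}^{-1}),\\
\mathsf B_{n,n}&\cong D_n\otimes\beta\gamma(\C^n)\otimes\bc(\C^n),\\
\mathsf B_{n,n-1}&\cong D_n\otimes\bc(\C^{n-1}).
\end{align*}
In the last two cases the first group acts through the left currents of $D_n$. The second acts diagonally on the free fields and through the right currents of $\GL_{n'}\subset\GL_n$.
\end{thm}

\begin{proof}
In $\mathsf F_n$ the weight zero space is $\C$. So the operator products of fields of weight $1/2$ have only a scalar simple pole. By Lemma \ref{lem:pair} this pairing is nondegenerate, and these fields generate the stated free field algebra. That algebra is simple, so it embeds in $\mathsf F_n$. By Lemma \ref{lem:char} the embedding is surjective.

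Now let $B=\mathsf B_{n,n'}$. Then $B^0$ is a commutative algebra which is isomorphic to $\cO(\GL_n)$ as a $\Gamma$-module. For the first group, the standard representation and its dual each occur $n$ times in $B^0$. Arrange these copies as the columns of a matrix $\mathsf g$ and the rows of a matrix $\mathsf g'$. The entries of $\mathsf g'\mathsf g$ are invariant under the first group, hence scalars. By Lemma \ref{lem:pair} this scalar matrix is invertible. So $\mathsf g$ is invertible. Together with the first currents it defines a homomorphism $D_n\to B$.

Consider the vectors of weight $1/2$ which are invariant under the first group. By Lemma \ref{lem:char} they have the representation content of the stated free fields. Their pairing takes scalar values, and it is nondegenerate by Lemma \ref{lem:pair}. For reasons of weight they commute with $\mathsf g$ and with the first currents. We obtain a homomorphism from the stated tensor product to $B$. It is injective by simplicity, and surjective by Lemma \ref{lem:char}.

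In each case, the given currents and the standard ones have the same singular operator products with the generators. Their difference is central of weight one, hence zero.
\end{proof}

Exchanging left and right gives the same description of the block $\mathsf B_{n-1,n}$ built on $W^L_{n-1}\otimes W^R_n$.

\section{Mirror Symmetry}\label{sec:mirror}

\subsection{Linear and cyclic quivers}

Let $\mathbf v,\mathbf w$ be dimension vectors on $\mathbb Z/\ell$ with $\mathbf w\neq0$. We assume that $w_i=0$ whenever $v_i=0$, and that $v_i$ and $v_{i+1}$ are never both zero. Put $V_i=\C^{v_i}$ and $u_i=w_i+v_{i-1}+v_{i+1}-2v_i$. Following \cite{CG}, the A-twisted algebra $\cV^A(\mathbf v,\mathbf w)$ is the degree zero relative BRST cohomology, for $\prod_i\GL(V_i)$, of
\begin{equation}\label{eq:Aside}
\bigotimes_i\beta\gamma\bigl(\Hom(V_i,V_{i+1})\oplus V_i^{\oplus w_i}\bigr)\otimes\bc\bigl(V_i^{\oplus u_i}\oplus\Hom(\det V_i,\det V_{i+1})\bigr).
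\end{equation}
The algebra $\cV(\mathbf v,\mathbf w)$ of \cite{CSYZ2} has a Heisenberg algebra of level $\mathsf C$ in place of the determinant fermions. For a linear quiver, its tensor product with a free boson is the part of $\cV^A$ in which all determinant fermion numbers vanish.

Assume \eqref{eq:cond}, and let $p_i\ge0$ be the difference of its two sides. To the node $i$ attach a path of ranks as follows. It starts at $\max(v_{i-1},v_i)$, descends in unit steps to $v_i$, takes $p_i$ level steps, and ascends in unit steps to $\max(v_i,v_{i+1})$. It has $u_i$ steps in all. These paths join into a closed path.

The \emph{mirror quiver} $(G^!,N^!)$ has a gauge node of the given rank at each vertex of the closed path. It has an arrow for each step, and one flavor at each of the $\ell$ junctions. This is the Hanany--Witten mirror \cite{HW}: the steps are the D5-branes of the original theory, and the junctions are its NS5-branes.

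\begin{example}
For $\mathbf v=(n,\dots,n)$ every $\mathbf w\ne0$ is allowed. The mirror is cyclic, with $\sum_iw_i$ nodes of rank $n$ and $\ell$ flavors. These are the pairs of \cite{dBHOO}. The case $\ell=w=1$ is the self-mirror quiver of $\operatorname{Hilb}^n(\C^2)$.

For $\mathbf v=(0,k)$ and $\mathbf w=(0,n)$ with $n\ge2k$, the quiver variety is $T^*\mathrm{Gr}(k,n)$. The mirror has $n-1$ nodes of ranks $1,2,\dots,k,\dots,k,\dots,2,1$. Its two flavors lie on the first and last nodes of rank $k$.
\end{example}

\begin{thm}\label{thm:mirror}
Assume \eqref{eq:cond}. Then the BRST cohomology of \eqref{eq:Aside} vanishes in all nonzero degrees, $\cV^A(\mathbf v,\mathbf w)$ is simple, and
\[
\cV^B(G^!,N^!)\cong\cV^A(\mathbf v,\mathbf w)\otimes\bc^r,\qquad r=\dim N^!-\ell-\mathbf u\cdot\mathbf v .
\]
\end{thm}

\begin{proof}
Go around the closed path. Write down $D_n$ for each flavor at a node of rank $n$, and $W^L_n\otimes W^R_{n'}$ for each step from $n$ to $n'$. Let $\mathbf A$ be the tensor product of these algebras. It is an oper algebra with a separate oper for each $D$, $W^L$ and $W^R$. Couple it to the corresponding fundamental and bifundamental representations, whose sum we call $\mathbf N$. Gauge the right currents of each term together with the left currents of the next. We compute $H(K(\mathbf A,\mathbf N))$ in two ways.

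Both computations reduce in stages. This is legitimate because each stage is concentrated in degree zero, and the ghost number is bounded in each sector and weight.

First, a node of rank $n$ with $k$ flavors contributes $W_n^R\otimes D_n^{\otimes k}\otimes W_n^L$ to $\mathbf A$. By (C3) its reduction is $I_n$, and all its opers become the oper of $I_n$. Thus $H(\mathbf A)=I_{G^!}$, in degree zero. Proposition \ref{prop:K}(2) gives
\[
H(K(\mathbf A,\mathbf N))=\cV^B(G^!,N^!),
\]
also in degree zero.

Second, by Proposition \ref{prop:K}(3), $K(\mathbf A,\mathbf N)$ is a tensor product of blocks and neutral fermions. Substitute Theorem \ref{thm:blocks}. Each step now carries a factor $D_n$, which we remove by (C3). For descending and level steps we use the gauge group on the left of the step, and for ascending steps the one on its right. No group is used twice. In the path of the node $i$ exactly one group remains. It is $\GL(V_i)$, embedded in the standard way in the groups that were removed.

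It remains to list the free fields. The junction between $i$ and $i+1$ carries $\beta\gamma(\operatorname{Mat}_n)$ with $n=\max(v_i,v_{i+1})$, and one determinant fermion. Under $\GL(V_i)\times\GL(V_{i+1})$ the matrix splits into the bifundamental and $|v_i-v_{i+1}|$ fundamentals of the larger group. The level steps add $p_i$ fundamentals at the node $i$. The total there is
\[
(v_i-v_{i-1})_++(v_i-v_{i+1})_++p_i=w_i .
\]
Each of the $u_i$ steps carries some $\bc(\C^k)$ with $k\ge v_i$. This splits into $\bc(V_i)$ and neutral fermions. We have obtained \eqref{eq:Aside}, tensored with neutral fermions.

Altogether there are $\dim N^!$ fermion pairs, and $\ell+\mathbf u\cdot\mathbf v$ of them occur in \eqref{eq:Aside}. This gives $r$. Comparing the two computations proves the isomorphism and the vanishing. Simplicity follows from Theorem \ref{thm:A}.
\end{proof}

\subsection{Star-shaped quivers}

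Arakawa \cite{A} constructed the genus zero class $\mathcal S$ algebras for $\mathrm{SL}_n$. The algebra with $b$ punctures contains $b$ integrable critical current algebras, which share their center. Drinfeld--Sokolov reduction at one puncture lowers $b$ by one, and $b=0$ gives the chiral universal centralizer.

Let $\mathbf V_b$ be the version for $\GL_n$. It is obtained by tensoring with $D_1$, which supplies the central current at every puncture, and keeping the part on which the currents integrate to $\GL_n$. Then $\mathbf V_0=I_n$ and $\DS(\mathbf V_{b+1})=\mathbf V_b$, compatibly with the opers.

\begin{thm}\label{thm:star}
Let $(G,N)$ be the unframed quiver with a central node of rank $n$ and $b$ legs of ranks $n-1,\dots,1$. Then $\cV^B(G,N)\cong\mathbf V_b\otimes\bc^{\dim N}$.
\end{thm}

\begin{proof}
Let $N_0=\bigoplus_{i<n}\Hom(\C^i,\C^{i+1})$. For an oper algebra $A$ for $\GL_n$, put
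\[
\mathcal L(A)=K(I_1\otimes\dots\otimes I_{n-1}\otimes A,\ N_0).
\]
By \eqref{eq:K}, $\cV^B(G,N)=\mathcal L^b(I_n)$.

Glue the blocks $\mathsf B_{0,1},\mathsf B_{1,2},\dots,\mathsf B_{n-1,n}$, with their neutral fermions, to one puncture of $\mathbf V_{k+1}$. We repeat the two computations in the proof of Theorem \ref{thm:mirror}. The first gives $\mathcal L(\DS(\mathbf V_{k+1}))=\mathcal L(\mathbf V_k)$. In the second, all steps are ascending, and removing $D_n,\dots,D_1$ uses up every gauge group. It gives $\mathbf V_{k+1}\otimes\bc^{\dim N_0}$. The resulting isomorphism preserves the oper of rank $n$, so induction on $k$ finishes the proof.
\end{proof}

\appendix

\section{Flat Frames}\label{app}

We prove Proposition \ref{prop:frame}. Regard $A^\fr$ as the space of $A$-valued regular functions of $x\in G$. In the sector $m$, give $x_{ij}$ the weight $(m+\rho)_i$. The entries of $g(z)=\Phi(z)x$ are then homogeneous.

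\emph{Step 1: a flat frame on $\mathbb P^1$.} Let $A^\vee$ be the sum of the duals of the weight spaces of the sectors. Set
\[
M=(A^\vee\otimes A\otimes A)[w^{\pm1}],\qquad \mu(\lambda\otimes a\otimes v)=\langle\lambda,Y(a,w)v\rangle .
\]
The commutative ring $\mathcal B=\cR^{\otimes3}[w^{\pm1}]$ acts on $M$. Let $\overline M$ be the quotient of $M$ by the largest submodule contained in $\ker\mu$. Fix the image $\xi\in\overline M$ of a homogeneous tensor $\lambda\otimes a\otimes v$, and put $R=\mathcal B/\operatorname{Ann}\xi$.

The three tensor factors give opers over $R((z^{-1}))$, $R((z-w))$ and $R((z))$. Multiply a coefficient $S_i$ by any element of $\C[z^{\pm1},w^{\pm1},(z-w)^{-1}]$ and sum the three residues. By the Jacobi identity, the resulting operator maps $M$ into $\ker\mu$. Its image is a submodule, so it vanishes on $\overline M$. By the converse of the residue theorem, the three opers are expansions of a single oper over $R[z^{\pm1},(z-w)^{-1}]$.

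The matrix $\Phi$ gives fundamental matrices $\Phi^\infty,\Phi^w,\Phi^0$ at the three points. At $\infty$ we use the transposed operators; these form a Laurent series in $z^{-1}$ because the weights in a sector are bounded below. Beauville--Laszlo gluing along these matrices produces a vector bundle on $\mathbb P^1_R$ with a regular relative connection. A bundle with connection on $\mathbb P^1$ over a field of characteristic zero is trivial. By base change our bundle is pulled back from $R$. Its connection is trivial too, since $\mathbb P^1$ has no regular one-forms. Hence $\Phi^\infty$ is the expansion of a matrix
\[
\Psi\in G\bigl(R[z^{\pm1},(z-w)^{-1}]\bigr).
\]
The expansions of $\Psi$ at $0$ and $w$ are $\Phi^0U$ and $\Phi^wU'$, with $U,U'\in G(R)$. By uniqueness, the entries of $U$ define homogeneous commuting operators on $\overline M$.

\emph{Step 2: extension of vertex operators.} For $a,v\in A$ and $\varphi\in\cO(G)$ define
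\[
\bigl\langle\lambda,\ (Y(a,w)(v\otimes\varphi))(x)\bigr\rangle=\mu\bigl(\varphi(Ux)\,\xi\bigr).
\]
For fixed $a$ and $v$, only finitely many sectors of $\lambda$ contribute. Indeed, if $\xi\ne0$ then $R$ has a $\C$-point, since it has countable dimension. At that point we get opers whose solutions are rational functions with poles of bounded order at $0$ and $w$. Their degrees are the exponents of the sector of $\lambda$, so these exponents are bounded below. Their sum is fixed by the Wronskian.

By homogeneity, $Y(a,w)$ is therefore a field on $A^\fr$. It extends the given field on $A$ and commutes with right translations.

The matrix elements of $g(z)Y(a,w)$ and $Y(a,w)g(z)$ are the expansions at $\infty$ and at $0$ of $\mu(\Psi(z)x\,\varphi(Ux)\,\xi)$. The pole of this function at $z=w$ is bounded by that of $\Phi(z-w)a$, which depends only on $a$. So $Y(a,w)$ is local with $g$, and likewise with $g^{-1}$.

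\emph{Step 3: the axioms.} We have $\cA=-\partial g\,g^{-1}$ and $x=\Phi^{-1}g$. Hence the modes of $g^{\pm1}$ generate $A^\fr$ from $A$. Suppose that an operator-valued series $X(w_1,\dots,w_k)$ kills $A$, and that
\[
\prod_i(z-w_i)^p\,[g^{\pm1}(z),X]=0\qquad\text{for some }p .
\]
Then $X=0$. Indeed, if $Xv=0$ then $Xg^{\pm1}(z)v$ is a Laurent series in $z$ killed by $\prod_i(z-w_i)^p$, so it vanishes. Applying this to $(w_1-w_2)^{p'}[Y(a,w_1),Y(a',w_2)]$ for large $p'$ proves mutual locality.

Since $[T,\cA]=\partial\cA$, the matrix $[T,\Phi]-\partial\Phi$ is killed by $\nabla$. It therefore equals $\Phi\vartheta$ with $\vartheta$ independent of $z$. Put
\[
T^\fr=T-\sum_{i,j}(\vartheta x)_{ij}\,\frac{\partial}{\partial x_{ij}} .
\]
This operator kills the vacuum and satisfies $[T^\fr,g]=\partial g$. The series $[T^\fr,Y(a,w)]-\partial_wY(a,w)$ kills $A$ and is local with $g^{\pm1}$, so it vanishes. The reconstruction theorem \cite[Theorem 4.4.1]{FBZ} now gives the vertex algebra structure.

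Finally, a $G$-stable ideal $\mathcal J$ is stable under multiplication by $\cO(G)$. Hence $\mathcal J=\mathcal J^G\otimes\cO(G)$, where $\mathcal J^G$ is an ideal of $A$. This proves the last assertion. \qed

\begin{thebibliography}{dBHOO}

\bibitem[A]{A} T.~Arakawa, \emph{Chiral algebras of class $\mathcal S$ and Moore--Tachikawa symplectic varieties}, arXiv:1811.01577.

\bibitem[ACF]{ACF} T.~Arakawa, T.~Creutzig, B.~Feigin, \emph{Urod algebras and translation of W-algebras}, arXiv:2010.02427.

\bibitem[AF]{AF} T.~Arakawa, E.~Frenkel, \emph{Quantum Langlands duality of representations of W-algebras}, arXiv:1807.01536.

\bibitem[AFM]{AFM} T.~Arakawa, A.~Ferrari, S.~M\"oller, \emph{Vertex superalgebras for hypertoric varieties and 3d abelian gauge theories}, arXiv:2606.24708.

\bibitem[AG]{AG} S.~Arkhipov, D.~Gaitsgory, \emph{Differential operators on the loop group via chiral algebras}, Int. Math. Res. Not. (2002), 165--210.

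\bibitem[AKM]{AKM} T.~Arakawa, T.~Kuwabara, S.~M\"oller, \emph{Hilbert schemes of points in the plane and quasi-lisse vertex algebras with $\mathcal N=4$ symmetry}, arXiv:2309.17308.

\bibitem[BCDN]{BCDN} A.~Ballin, T.~Creutzig, T.~Dimofte, W.~Niu, \emph{3d mirror symmetry of braided tensor categories}, arXiv:2304.11001.

\bibitem[BDF]{BDF} J.~Bourdier, N.~Drukker, J.~Felix, \emph{The $\mathcal N=2$ Schur index from free fermions}, arXiv:1510.07041.

\bibitem[BFN]{BFN} A.~Braverman, M.~Finkelberg, H.~Nakajima, \emph{Ring objects in the equivariant derived Satake category from Coulomb branches}, arXiv:1706.02112.

\bibitem[BTX]{BTX} F.~Benini, Y.~Tachikawa, D.~Xie, \emph{Mirrors of 3d Sicilian theories}, arXiv:1007.0992.

\bibitem[CG]{CG} K.~Costello, D.~Gaiotto, \emph{Vertex operator algebras and 3d $\mathcal N=4$ gauge theories}, arXiv:1804.06460.

\bibitem[CSYZ1]{CSYZ1} I.~Coman, M.~Shim, M.~Yamazaki, Y.~Zhou, \emph{Affine $\mathcal W$-algebras and Miura maps from 3d $\mathcal N=4$ non-Abelian quiver gauge theories}, arXiv:2312.13363.

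\bibitem[CSYZ2]{CSYZ2} I.~Coman, M.~Shim, M.~Yamazaki, Y.~Zhou, \emph{Chiralization of quiver varieties}, arXiv:2606.23807.

\bibitem[dBHOO]{dBHOO} J.~de Boer, K.~Hori, H.~Ooguri, Y.~Oz, \emph{Mirror symmetry in three-dimensional gauge theories, quivers and D-branes}, arXiv:hep-th/9611063.

\bibitem[FBZ]{FBZ} E.~Frenkel, D.~Ben-Zvi, \emph{Vertex algebras and algebraic curves}, 2nd ed., Amer. Math. Soc., 2004.

\bibitem[FG]{FG} E.~Frenkel, D.~Gaitsgory, \emph{Local geometric Langlands correspondence: the spherical case}, arXiv:0711.1132.

\bibitem[FG2]{FG2} E.~Frenkel, D.~Gaitsgory, \emph{Weyl modules and opers without monodromy}, arXiv:0706.3725.

\bibitem[FL]{FL} B.~Feigin, S.~Lentner, \emph{Vertex algebras with big center and a Kazhdan--Lusztig correspondence}, arXiv:2210.13337.

\bibitem[GS]{GS} P.~Goddard, A.~Schwimmer, \emph{Factoring out free fermions and superconformal algebras}, Phys. Lett. B 214 (1988), 209--214.

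\bibitem[HW]{HW} A.~Hanany, E.~Witten, \emph{Type IIB superstrings, BPS monopoles, and three-dimensional gauge dynamics}, arXiv:hep-th/9611230.

\bibitem[NT]{NT} H.~Nakajima, Y.~Takayama, \emph{Cherkis bow varieties and Coulomb branches of quiver gauge theories of affine type A}, arXiv:1606.02002.

\bibitem[O]{O} T.~Okazaki, \emph{Mirror symmetry of $\mathcal N=(0,4)$ boundary conditions with Nahm poles}, arXiv:2611.18118.

\bibitem[Y]{Y} Y.~Yoshida, \emph{B-twisted boundary VOAs for 3d $\mathcal N=4$ non-abelian gauge theories: foundations}, arXiv:2612.41182.

\end{thebibliography}

\end{document}
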